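\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\D}{\mathbb D}\newcommand{\Z}{\mathbb Z}\newcommand{\bQ}{\mathbf Q}
\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}\newcommand{\sS}{\mathsf S}\newcommand{\one}{\mathbf 1}
\newcommand{\CLE}{\mathrm{CLE}}\newcommand{\CR}{\mathrm{CR}}
\newcommand{\LF}{\mathrm{LF}}\newcommand{\GD}{\mathrm{GD}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The monochromatic arm exponents of conformal loop ensembles}
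\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the monochromatic $k$-arm exponent of the conformal loop ensemble $\CLE_\kappa$ for every $k\ge3$ and every $\kappa\in(4,8)$. It is given by the solution of one scalar integral equation of thermodynamic Bethe ansatz type, in which $k$ enters only as a power. This yields the exponent for $k$ disjoint open arms in the critical FK-Ising model, and in every critical random-cluster model with $q\in[1,4)$ whose loops converge to $\CLE$. For large $k$ the exponent is exponentially close to $(1-c)(k^2-1)/12$, where $c$ is the central charge. The proof explores the $\CLE$ on a Liouville quantum gravity disk in $k$ layers that wind around the origin. The boundary lengths of the layers give rise to the Faddeev--Volkov spin chain, whose leading eigenvalue we find from a quantum Wronskian identity.
\end{abstract}
\maketitle

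\section{Introduction}
Arm exponents describe the probability that disjoint paths of prescribed types cross a large annulus in a critical planar model. When open and dual paths are both present, the paths can be followed by interfaces, and the exponents can be computed with the Schramm--Loewner evolution (SLE) \cite{SW,Wu}. The one-arm exponent is also known \cite{LSW,SSW}. The remaining case is that of $k\ge2$ disjoint open paths. The corresponding \emph{monochromatic} exponents measure how well a critical cluster is connected. No interface follows these paths, and there is no first path from which to start an exploration.

Progress on such questions has come from coupling the conformal loop ensemble (CLE) with Liouville quantum gravity (LQG). Ang, Remy and Sun \cite{ARS22} showed that the laws of the conformal radius and the modulus associated with a CLE loop can be read off from the law of quantum boundary lengths. Nolin, Qian, Sun and Zhuang \cite{NQSZ} used LQG to compute the backbone exponent, which is the case $k=2$, for percolation and in a continuum form for all $\kappa\in(4,8)$. They asked for the values with $k\ge3$. For percolation, these exponents lie strictly between consecutive polychromatic ones \cite{BN}. Cai \cite{Cai} recently characterized them as spectral thresholds of explicit integral operators, and found the value $0.76928375\ldots$ for $k=3$. For the other random-cluster models we know of no formula, proved or conjectured, with $k\ge 3$. Those models have neither the color-switching symmetry nor the locality of percolation.

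In this paper we solve the problem for the whole range $\kappa\in(4,8)$. We state the result for CLE in Section~\ref{ss:cle} and its lattice consequence in Section~\ref{ss:fk}. We describe the method in Section~\ref{ss:method} and list some questions in Section~\ref{ss:outlook}.

\medskip\noindent\textbf{Notation.} Throughout the paper $k\ge3$ and $\kappa\in(4,8)$ are fixed, and
\[
g=\frac4\kappa\in\Big(\frac12,1\Big),\qquad \delta=\frac{1-g}2,\qquad \eta=\frac{1+g}2,\qquad \beta=2g-1.
\]
Indices of vectors in $\R^k$ are taken modulo $k$. We write $|a|=\sum_j|a_j|$ and $\one=(1,\dots,1)$.

\subsection{Monochromatic arm exponents for CLE}\label{ss:cle}
Consider a non-nested $\CLE_\kappa$ in the unit disk $\D$ \cite{She}. Its loops play the role of the dual clusters that border the open cluster of the boundary. A point where two loops touch plays the role of a single open edge. By Menger's theorem, $k$ disjoint arms correspond to the absence of a circuit with fewer than $k$ such points.

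\begin{definition}\label{def:pocket}
A \emph{pocket} is a Jordan domain $P\ni0$ which is a component of the complement of $k$ distinct loops, is not surrounded by any of them, and whose boundary consists of one arc of each. We call these loops the \emph{walls} and these arcs the \emph{sides} of $P$.

The pocket is \emph{$k$-connected} if no closed curve made of fewer than $k$ arcs of loops not contained in $\overline P$ winds around $0$. It is \emph{$h$-separated} if each side has harmonic measure at least $h$ seen from $0$.
\end{definition}

A $k$-connected, $h$-separated pocket is the continuum form of $k$ disjoint open arms that are well separated at their inner end. Fix $h\in(0,1/k)$. Let $\CR(P)$ be the conformal radius of $P$ seen from $0$, and set
\[
Z(\xi)=\E\sum_P\CR(P)^{-\xi},
\]
where the sum is over $k$-connected $h$-separated pockets.

To state the answer, let
\begin{equation}\label{eq:t}
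t(\lambda)=\frac{|\sin(\pi/g)|}{g\sin(\pi g)}\cdot\frac{\cosh(2\pi\lambda)+\cos(\pi g)}{\cosh(2\pi\lambda/g)+\cos(\pi/g)},\qquad\lambda\in\R .
\end{equation}
This function decays exponentially, and $0<t(\lambda)\le t(0)<1$. For an even function $L\in L^1(\R)$ with $\widehat L(x)=\int e^{i\lambda x}L(\lambda)\,d\lambda$, let
\[
\cK L(\lambda)=\frac1{4\pi}\int_\R\frac{\cosh(\delta x)\,\big(\cosh(\delta x)-\cos(\lambda x)\big)}{\sinh(x/2)\sinh(gx/2)}\,\widehat L(x)\,dx .
\]

\begin{theorem}\label{thm:main}
There is a unique family $(L_z)_{0<z\le1}$ of even, non-negative, integrable solutions of
\begin{equation}\label{eq:tba}
L_z(\lambda)=-\log\Big(1-z\,t(\lambda)^k\,e^{-\cK L_z(\lambda)}\Big)
\end{equation}
such that, for each $\lambda$, the map $z\mapsto L_z(\lambda)$ is analytic on $(0,1)$ and continuous at $1$. Set
\begin{equation}\label{eq:xi}
\theta_k=\frac1{2\pi}\int_\R L_1(\lambda)\,d\lambda,\qquad
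\xi_k(\kappa)=\frac{\big(k(1-g)+\theta_k\big)^2-(1-g)^2}{2g}.
\end{equation}
Then for every $h\in(0,1/k)$ we have $Z(\xi)<\infty$ if $\xi<\xi_k(\kappa)$, and $Z(\xi)=\infty$ if $\xi>\xi_k(\kappa)$.
\end{theorem}

The parameter $z$ only selects a solution at $z=1$. When $k$ is large, \eqref{eq:tba} is a contraction at $z=1$ and no selection is needed. For $k=1$ and $k=2$, the functional equation behind \eqref{eq:tba} has elementary solutions. They return the one-arm exponent and the backbone equation of \cite{NQSZ} for every $\kappa$; see Remark~\ref{rmk:check}.

\begin{corollary}\label{cor:large}
Let $c=1-6(1-g)^2/g$ be the central charge. As $k\to\infty$,
\[
\xi_k(\kappa)-\frac{(1-c)(k^2-1)}{12}\ \sim\ \frac{k(1-g)}{2\pi g}\int_\R t(\lambda)^k\,d\lambda .
\]
In particular, the left side is exponentially small.
\end{corollary}

The exponent for $k$ alternating arms grows like $gk^2/8$ \cite{Wu}, while $\xi_k(\kappa)$ grows like $(1-g)^2k^2/(2g)$. So for large $k$ the monochromatic exponent is the smaller of the two when $\kappa<6$, and the larger when $\kappa>6$. The leading terms agree only for percolation.

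\subsection{The random-cluster model}\label{ss:fk}
Consider the critical random-cluster model on $\Z^2$ with cluster weight $q$. Let $\pi_k(n,N)$ be the probability that $k$ edge-disjoint open paths join the circles of radii $n$ and $N$ around $0$.

\begin{theorem}\label{thm:fk}
Let $q\in[1,4)$, and let $\kappa\in(4,6]$ satisfy $\sqrt q=-2\cos(4\pi/\kappa)$. Suppose that the loops of the model in $\D$ with wired boundary conditions converge to $\CLE_\kappa$ as the mesh tends to zero. Then
\[
\pi_k(k,N)=N^{-\xi_k(\kappa)+o(1)}\qquad\text{as }N\to\infty .
\]
In particular, this holds for the FK-Ising model, where $q=2$ and $g=3/4$.
\end{theorem}
The convergence for $q=2$ is due to Kemppainen and Smirnov \cite{KS}.

\subsection{Winding layers and the Faddeev--Volkov chain}\label{ss:method}
The proof of Theorem~\ref{thm:main} has three steps.
\begin{enumerate}
\item A pocket is $k$-connected exactly when the loops outside it admit integer heights that differ by at most one between touching loops and increase by $k$ after one turn around $0$. The largest such height function can be revealed by $k$ explorers, each of which follows the loops found by the previous one.
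\item On an LQG disk each explorer is described by stable L\'evy processes \cite{MSW21}. Changing the bulk insertion of the Liouville field, as in \cite{ARS21,ARS22}, converts conformal radii into boundary lengths. Then $\theta_k$ becomes the exponent for the event that the explorers go far without blocking each other.
\item The blocking configurations form a renewal process. Its Green's function is a transfer matrix of the Faddeev--Volkov model \cite{FV,BMS}, and we compute the leading eigenvalue of this matrix.
\end{enumerate}
The first step is inspired by the peeling by layers \cite{BC} and the slice decomposition \cite{BG} of planar maps. The route from commuting operators to a quantum Wronskian and then to an integral equation is modeled on the sinh-Gordon theory \cite{BT,Zam}. We prove the form of it that we need, including the absence of zeros on which it depends.

\subsection{Perspectives and outlook}\label{ss:outlook}
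\begin{enumerate}
\item Theorem~\ref{thm:main} concerns arms that are separated at their inner end. We remove this condition only in Theorem~\ref{thm:fk}, where positive association is available. An arm separation theorem for CLE would remove it for all $\kappa$.
\item In the spirit of \cite{ARS22}, one can ask for the probability of $k$ disjoint crossings of an annulus as a function of its modulus. We expect the other eigenvalues of the same chain to appear in its expansion.
\item The limit $\kappa\downarrow4$ with $k(\kappa-4)$ fixed should describe circuits in the conformally invariant metric on $\CLE_4$.
\end{enumerate}

\subsection*{Organization of the paper}
Section~\ref{sec:layers} constructs the exploration. Section~\ref{sec:kpz} expresses $Z(\xi)$ through stable subordinators, and Section~\ref{sec:perron} reduces the resulting exponent to a Perron eigenvalue. Section~\ref{sec:wronskian} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:large}. Section~\ref{sec:fk} proves Theorem~\ref{thm:fk}.

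\section{Exploring CLE by winding layers}\label{sec:layers}
In this section we recall the exploration of CLE on a generalized quantum disk. We then show that $k$ such explorations find each $k$-connected pocket in essentially one way.

\subsection{Background on CLE and generalized quantum disks}
We use two standard almost sure properties of $\CLE_\kappa$; see \cite{She,MSW17,MW}. First, each loop is joined to $\partial\D$ by a finite chain of touching loops. Second, the loops visit no point three times and no boundary point twice. In particular, two chains of loops can cross only by sharing a loop.

Let $\gamma=2\sqrt g$ and $Q=\frac\gamma2+\frac2\gamma$. Let $\LF^\alpha$ be the law of $\phi=\phi_0-\alpha\log|\cdot|+\mathbf c$ on $\D$. Here $\phi_0$ is a free boundary Gaussian free field with mean zero on $\partial\D$, and $\mathbf c$ is sampled from $e^{(\alpha-Q)c}dc$. Set
\[
p=\frac\gamma2(\alpha-Q).
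\]

Following \cite{DMS,MSW21}, we attach to $\partial \D$ a Poisson collection of looptrees of quantum disks, which we call \emph{trees}. Per unit of quantum length, trees of generalized boundary length $x$ have intensity proportional to $x^{-1-g}dx$. We denote the law of the resulting surface by $\GD^\alpha$. The disk containing $0$ is its \emph{root disk}. Each disk carries an independent $\CLE_\kappa$. From now on, length means generalized length unless we say otherwise.

For $p>-g$ we can write $\GD^\alpha=\int\GD^\alpha(\ell)\,d\ell$, where $\ell$ is the total length. The mass of $\GD^\alpha(\ell)$ is finite and proportional to $\ell^{p-1}$. Let $\P_\alpha$ be the probability measure proportional to $\GD^\alpha(1)$, with a uniform marked point on the boundary. The case $\alpha=\gamma$, where $p=g-1$, is the generalized quantum disk with a point sampled from its area; see \cite[Theorem 3.4]{ARS21} and \cite{ACSW}.

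We picture the universal cover of the punctured surface with the boundary at the bottom and the origin at the top. Let $\vartheta$ be the deck transformation to the right. An \emph{explorer} starts from a boundary point and moves by the following rules.
\begin{itemize}
\item It follows the boundary to the left. It skips each boundary excursion that closes up without surrounding $0$. The simple path it traces is its \emph{trunk}.
\item When the trunk first meets a loop, that loop is \emph{discovered}. The loop is removed together with its interior, and its whole length is inserted in the boundary just to the right of the explorer.
\item When the trunk passes through a pinch point of the unexplored surface, the part not containing $0$ is cut off. This is a \emph{left piece} if it lies ahead of the explorer, and a \emph{right piece} if it lies behind.
\end{itemize}
Parametrize the trunk by quantum length. Let $C_t$ be the total length of the left pieces. Let $R_t$ be the total length of the discovered loops minus that of the right pieces. The unexplored surface then has length $\ell_t=\ell_0+R_t-C_t$.

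Let $\mathfrak n=-2\cos(\pi g)$. Under a reference measure $\mathbf P$, let $C$ and $R$ be independent stable processes with
\[
\mathbf E\,e^{-aC_t}=e^{-ta^g},\qquad \mathbf E\,e^{ixR_t}=e^{-t[(ix)^g+\mathfrak n(-ix)^g]} .
\]

\begin{theorem}[{\cite[Sections 3 and 5]{MSW21}}]\label{thm:msw}
Let $\alpha=\gamma$, and rescale time by a suitable constant. Restrict to the event that no loop discovered by time $t$ surrounds $0$. Then the law of $(C,R)|_{[0,t]}$ has density $(\ell_t/\ell_0)^{g-1}1\{\inf_{s\le t}\ell_s>0\}$ with respect to $\mathbf P$. Given this process, the unexplored surface has law proportional to $\GD^\gamma(\ell_t)$. It carries independent CLEs, and the explorer sits at a uniform boundary point.
\end{theorem}
This is the totally asymmetric exploration of \cite{MSW21}, which is target invariant. For a boundary target the power is $-1-g$. For the interior target one also weights by the mean area, which is proportional to $\ell^{2g}$. The statement extends to stopping times in the usual way.

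\subsection{Schedules and heights}
We now run $k$ explorers on a sample from $\P_\alpha$. They divide the boundary of the unexplored surface into \emph{arcs}. Explorer $j$ consumes arc $j-1$ from its right end, and the loops it discovers are added to the left end of arc $j$.

Initially the whole boundary is arc $k$, and explorer $1$ is at the marked point. For $2\le j\le k$, explorer $j$ is \emph{launched} at its first move, from the right end of arc $j-1$. Until then, the right pieces of explorer $j-1$ may contain parts of the original boundary. For $j<k$, let $m_j$ be the running maximum of $-R_j$, frozen at the launch of explorer $j+1$. The arcs have lengths
\[
\ell_j=m_j+R_j-C_{j+1}\quad(j<k),\qquad \ell_k=1-\sum_{j<k}m_j+R_k-C_1 ,
\]
where each pair $(C_j,R_j)$ runs on its own clock.

A \emph{move} runs one explorer until it has discovered a prescribed number of loops longer than a prescribed rational. A \emph{schedule} is a finite list of moves, so there are countably many schedules. Its \emph{record} is the resulting collection of $k$ stopped paths $(C_j,R_j)$.

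A schedule is \emph{legal} if no discovered loop surrounds $0$, and $\ell_{j-1}$ stays positive from the launch of explorer $j$ onwards, for each $j$. A legal schedule \emph{produces} a pocket $P$ if the final root disk is $P$ and the walls of $P$ are the last loops discovered by the $k$ explorers. Finally, a schedule is \emph{compatible} with a given record if, when run on these paths, it satisfies the positivity conditions and stops exactly at their ends.

\begin{proposition}\label{prop:layers}
Almost surely, a pocket is produced by some schedule if and only if it is $k$-connected. All schedules that produce it have the same record, and every schedule compatible with this record produces it.
\end{proposition}

\begin{proof}
We work in the universal cover, with the lifts of the loops not contained in $\overline P$. We label arcs and explorers by integers increasing from left to right. A discovered loop receives the label of the arc to which it is added. Cut the original boundary at the lifts of the marked point. This gives intervals $I_m$, $m\in\Z$, where $I_m$ has label $mk$ and $I_0$ lies just to the left of explorer $1$.

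Define the \emph{height} of a loop $F$ by
\[
H(F)=\min\{mk+N:\ \text{a chain of $N$ touching loops leads from $I_m$ to $F$}\}.
\]
Suppose that $P$ is $k$-connected. Erasing closed windings from a chain one at a time shows that all its turns around $0$, except a number bounded in terms of $F$, cost at least $k$ loops each. Hence $H$ is finite. Moreover $H(\vartheta F)=H(F)+k$, and the heights of touching loops differ by at most one. It follows that consecutive walls have consecutive heights.

\smallskip\noindent\emph{Step 1: labels are heights.}
Suppose that a schedule produces $P$. Each arc then appears on the boundary of the root disk, so the explorers lie in distinct trees. Extend the labels to all loops outside $P$ by giving the value $j$ to the loops in the following regions:
\begin{itemize}
\item the right pieces of explorer $j$ and the left pieces of explorer $j+1$;
\item the final tree containing explorer $j$, and the final trees contained in arc $j$.
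\end{itemize}
A point where two loops touch lies in a piece, in a final tree, or on a trunk. By legality, the loops that meet there have labels in $\{j-1,j\}$ for some $j$. So labels of touching loops differ by at most one. Since labels increase by $k$ under $\vartheta$, the pocket is $k$-connected.

In the same way, a loop touching $I_m$ has label at most $mk+1$. Hence the height of each loop is at least its label. Conversely, a discovered loop of label $j$ is met at a length-typical point of arc $j-1$. This point lies on a loop or an interval of label $j-1$. By induction over the moves, the height of each discovered loop equals its label.

\smallskip\noindent\emph{Step 2: uniqueness.}
Let $U_j$ be the closure of the union of the loops of height less than $j$ and the intervals of label less than $j$. This set depends on $P$ but not on the schedule. By Step 1, trunk $j$ is contained in $U_j$, and no loop of height less than $j$ lies on its right. So the trunk follows the right boundary of $U_j$ until it meets the wall of height $j$.

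Trunk $1$ starts at the marked point. For $2\le j\le k$, legality forces trunk $j$ to start at the last point where trunk $j-1$ meets $I_1$. Thus $P$ determines the trunks. The trunks determine the discovered loops and the pieces, and hence the record.

\smallskip\noindent\emph{Step 3: changing the schedule.}
Run a second schedule that is compatible with this record, and argue by induction over its moves. By compatibility, explorer $j$ moves along a part of arc $j-1$ that has already been produced and that explorer $j-1$ never removes later. This is the curve it followed in the first schedule. The loops touching this curve from the unexplored side were discovered there by explorer $j$, so by induction no other explorer has taken them. The pieces contain no other explorer, again by compatibility. So the explorer finds the same loops and cuts off the same pieces.

\smallskip\noindent\emph{Step 4: existence.}
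Let $P$ be $k$-connected. Among the chains that realize the height of some lifted wall, choose one with the fewest loops. Translate it so that it starts from $I_0$, and call it $F_1,\dots,F_N$. Continue it to the right by the walls $F_{N+1},F_{N+2},\dots$. This gives an infinite chain $\cB$ with $H(F_n)=n$.

By minimality, $F_1,\dots,F_{N+k-1}$ project to distinct loops. Hence $\cB$ and $\vartheta\cB$ bound a \emph{corridor}. It starts on $I_0\cup I_1$, ends where the two chains merge, and is disjoint from the lift of $P$. For $n=1,\dots,N+k-1$ in turn, let explorer $n$ run until it discovers $F_n$. We show by induction that move $n$ is legal, that it stays in the corridor, and that the loops it discovers have height $n$.

The loop $F_n$ is undiscovered, because the earlier moves discovered only $F_1,\dots,F_{n-1}$ and loops strictly inside the corridor. It is joined to $P$ by undiscovered loops, so it lies in the root disk. It touches $F_{n-1}$, which is on arc $n-1$; here we set $F_0=I_0$. Therefore explorer $n$ meets $F_n$ before arc $n-1$ is exhausted.

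Until then the explorer follows three parts of arc $n-1$ in order. These are the side of $\vartheta F_{n-1-k}$ facing the corridor, if $n>k$; the loops discovered in move $n-1$; and the side of $F_{n-1}$ facing the corridor. So it stays in the corridor. In particular it does not discover the loop surrounding $0$, which lies in $\overline P$.

Let $F$ be a loop discovered in this move before $F_n$. It touches arc $n-1$, so $H(F)\le n$. Suppose that $H(F)<n$. Then the last part of a chain realizing $H(F)$ consists of undiscovered loops of height less than $n$. It leads to $F$ from an arc of label at most $n-2$. In the unexplored surface, such a chain must cross $F_n,F_{n+1},\dots$, whose heights are at least $n$. This is impossible, so $H(F)=n$.

It remains to show that no right piece contains another explorer. Otherwise trunk $n$ would meet an arc of label at least $n+1$ beyond that explorer. It cannot meet a loop of such an arc, because a loop touching the trunk has height at most $n$. It can meet the original boundary only at the bottom of the corridor, where the label is at most $k$. For $n<k$ this is allowed, since explorer $n+1$ has not been launched. So the move is legal.

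The last $k$ moves discover the walls, and no loop in $\overline P$ is discovered. Hence this schedule produces $P$.
\end{proof}

\section{From conformal radii to stable subordinators}\label{sec:kpz}
In this section we express $Z(\xi)$ in terms of $k$ independent bivariate subordinators. We fix $\theta>0$ and choose $\alpha$ and $\xi$ by
\begin{equation}\label{eq:param}
p=k(1-g)+\theta,\qquad \xi=\frac{p^2-(1-g)^2}{2g}.
\end{equation}

\subsection{Changing the insertion}
\begin{lemma}\label{lem:weight}
Fix a schedule, and let $D$ and $\ell$ be the final root disk and the final length. Consider the measure $\CR(D)^{-\xi}\,\P_\alpha$ restricted to the event that the schedule is legal. Under it, the law of the record is $\ell^p\,\mathbf P^{\otimes k}$ restricted to the positivity conditions. Given the record, the unexplored surface has law proportional to $\GD^\alpha(\ell)$.
\end{lemma}
\begin{proof}
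For $\alpha=\gamma$ and $\xi=0$, apply Theorem~\ref{thm:msw} to each move. The general case follows by the reweighting used in \cite[Section 4.2]{ARS21} and \cite[Section 5.2]{ARS22}, which we recall.

The complement of $D$ is a local set for $\phi$. The record is determined by the CLE, the trees and the field outside $D$. Let $\mathfrak h$ be the harmonic extension of $\phi$ into $D$. On the $\sigma$-algebra generated by these data, the density of $\LF^\alpha$ with respect to $\LF^\gamma$ is
\[
\CR(D)^{(\alpha^2-\gamma^2)/2}e^{(\alpha-\gamma)\mathfrak h(0)} .
\]
Let $f:\D\to D$ be conformal with $f(0)=0$. Let $\overline X$ be the mean of $\phi\circ f+Q\log|f'|$ on $\partial\D$. Then $\mathfrak h(0)=\overline X-Q\log\CR(D)$, so the density equals $\CR(D)^{\xi}e^{(\alpha-\gamma)\overline X}$. The second factor, together with the change of the logarithmic singularity, turns $\GD^\gamma(\ell)$ into $\GD^\alpha(\ell)$. The ratio of their masses is proportional to $\ell^{p-(g-1)}$, which gives the claim.
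\end{proof}

\subsection{The ladder process}
Let $(S,T)$ be the bivariate subordinator that records the values of $(C,R)$ at the ascending ladder times of $R$ under $\mathbf P$. A direct computation gives
\[
a^g+(ix)^g+\mathfrak n(-ix)^g=\Phi(a,-ix)\,\widehat\Phi(a,ix),
\]
where
\begin{equation}\label{eq:Phi}
\Phi(a,b)=\frac{a^{2g}+\mathfrak n\,a^gb^g+b^{2g}}{a+b},\qquad \widehat\Phi(a,b)=\frac{a-b}{a^g-b^g}.
\end{equation}
Both functions are analytic and non-zero for $\operatorname{Re}b>0$, and they grow polynomially. We apply the uniqueness of the Wiener--Hopf factorization \cite[Chapter VI]{Ber}. It shows that, for a suitable normalization of local time, $\Phi$ is the Laplace exponent of $(S,T)$. So $(S,T)$ is $\beta$-stable, and its law is symmetric in the two coordinates.

Similarly, $1/\widehat\Phi$ is the Laplace transform of the potential measure $\widehat U$ of the descending ladder process. Thus
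\[
\widehat U(ds,dv)\propto(s+v)^{-1-g}\,ds\,dv .
\]
This is also the occupation measure of an excursion of $R$ below its supremum, with $s$ the increment of $C$ and $v$ the depth. Such an excursion ends with a jump $\Delta>v$. Hence the L\'evy measure of $(S,T)$ is the law of $(s,\Delta-v)$, and its density is
\begin{equation}\label{eq:Pi}
\Pi(s,s')\propto\int_0^\infty(s+v)^{-1-g}(s'+v)^{-1-g}\,dv .
\end{equation}
This density is positive and decreasing in each variable.

Take independent copies $(S_j,T_j)$ for $1\le j\le k$. Given an initial \emph{stock} $w\in\R^k$ and times $l\in[0,\infty)^k$, set
\[
w_j(l)=w_j+T_{j-1}(l_{j-1})-S_j(l_j).
\]
This represents the length still available to explorer $j$. Suppose that each $l_j$ is a jump time, with jump $(\Delta S_j,\Delta T_j)$. We call $l$
\[
\text{a \emph{cut} if }0<w_j(l)<\Delta T_{j-1}\text{ for all }j,\qquad
\text{a \emph{deadlock} if }-\Delta S_j<w_j(l)<0\text{ for all }j .
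\]
The \emph{position} of $l$ is $T_k(l_k)$.

For $x>0$, let $\psi_j(x)$ be the value of $T_j$ when $S_j$ first exceeds $x$. For $x\le0$ let $\psi_j(x)=0$. Define
\[
\Psi_w(x)=\psi_k\big(w_k+\psi_{k-1}(\cdots\psi_1(w_1+x))\big),\qquad
M_w=\inf\{x\ge0:\Psi_w(x)\le x\}.
\]
Then $M_w$ is increasing in $w$, and $M_{cw}$ has the law of $cM_w$. Positions of deadlocks are fixed points of $\Psi_w$. So deadlocks are ordered, strictly in each coordinate, and by symmetry so are cuts. By the Mecke formula, the processes start afresh after a cut or a deadlock $l$, with stock $w(l)$. We call a cut \emph{reachable} if its position is at most $M_w$.

\begin{lemma}\label{lem:generic}
For Lebesgue-almost every $w$ such that $w_2,\dots,w_k$ are all negative, or all $w_j$ are positive, the following holds almost surely. The positive fixed points of $\Psi_w$ are isolated, and they are the positions of the deadlocks. Every bounded increasing orbit of $\Psi_w$ is eventually constant.
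\end{lemma}
\begin{proof}
At a positive fixed point, the arguments of all the $\psi_j$ are positive. Suppose that one of them lies strictly inside a jump of $S_j$. Then the next argument belongs to a countable set independent of $S_{j+1}$, so it also lies strictly inside a jump. Going around the cycle, we obtain a deadlock.

In every other case, $w$ lies in a linear image of the product of the closed ranges of the $(S_j,T_j)$. The same is true if there is an accumulation point of fixed points, or a limit of a strictly increasing orbit. This image has dimension at most $k\beta<k$, so it has measure zero.
\end{proof}

\subsection{Pockets and cuts}
Sample $(c_j,m_j)_{j\le k}$ from $\widehat U^{\otimes k}$, and set
\[
w_1=1-\sum_{j=1}^km_j-c_1,\qquad w_j=-c_j\quad(2\le j\le k).
\]
Let $\mu$ be the law of $w$ restricted to $\{w_1>0\}$. It is finite and absolutely continuous, and it is supported on $\{w\le\one\}$. For $A\subset\R^k$, let $\cI(A)$ be the expected number of reachable cuts $l$ with $w(l)\in A$, when the initial stock is sampled from $\mu$.

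\begin{proposition}\label{prop:kpz}
In the setting of \eqref{eq:param}, $Z(\xi)$ is finite if and only if
\[
\sum_{y\in2^\Z}y^\theta\,\cI([y,2y]^k)<\infty .
\]
\end{proposition}
\begin{proof}
Under $\P_\alpha$ the CLE is independent of the field, so we may compute $Z(\xi)$ under $\P_\alpha$. Enumerate the schedules, and keep a schedule only if it is the first one compatible with its own record. By Proposition~\ref{prop:layers}, each $k$-connected pocket is then produced exactly once.

Now sum Lemma~\ref{lem:weight} over the schedules. This gives $k$ independent paths, each stopped at a positive jump of $R_j$ chosen from the counting measure, and restricted to records that have a compatible schedule. The unexplored surface has law $\ell\,\GD^\alpha(\ell)$, up to a constant. This is the disintegration over $(\ell_1,\dots,\ell_k)$ of $\GD^\alpha$ with $k$ cyclically ordered points sampled from the length measure.

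Restrict to the case where these $k$ points lie in distinct trees. By the Mecke formula, the surface then consists of two independent parts.
\begin{itemize}
\item A sample from $\GD^\alpha$ with $k$ points sampled from the quantum length of the root disk. Let $W(x)\,dx$ be the law of the generalized lengths of its $k$ sides, restricted to the event that the points are $h$-separated.
\item The $k$ marked trees. The lengths $(s_j,v_j)$ of the $j$th tree to the left and right of its mark have law proportional to $\widehat U$.
\end{itemize}
Let $\Delta_j$ be the length of the last loop of explorer $j$. Let $x_{j+1}$ be the length of the side on arc $j$. A pocket is produced exactly when $x_{j+1}<\Delta_j-v_j$ for all $j$.

Next we decompose each path at the minimum of $R_j$. Let $(c_j,-m_j)$ be the value of $(C_j,R_j)$ there. Afterwards, the future infimum of $R_j$ increases by jumps, each of which occurs at a discovery. With each jump we associate the increment of $C_j$ over the interval of constancy that follows it. For the final discovery we use the pair $(s_j,\Delta_j-v_j)$.

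Reversing time turns the future infimum into a running supremum. Hence, by the compensation formula and \eqref{eq:Pi}, the pair $(c_j,m_j)$ has law $\widehat U$. The remaining pairs are the jumps of an independent copy of $(S,T)$, up to a jump time $l_j$ chosen from the counting measure. In these terms $x=w(l)$, and a pocket is produced exactly when $l$ is a cut.

In a compatible schedule, explorer $j+1$ can consume only the part of arc $j$ that is never removed later. So no schedule is faster than the cyclic one in which each explorer goes to the last jump of the future infimum that it can reach. The progress of this schedule is the orbit of $0$ under $\Psi_w$, until some explorer makes its final discovery. The inequalities defining a cut then allow all the others to finish. By Lemma~\ref{lem:generic}, a compatible schedule exists exactly when $l$ is reachable. We conclude that
\[
Z(\xi)=\mathrm{const}\cdot\int W(x)\,\cI(dx).
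\]

Whether a cut is reachable does not depend on the last increments $\Delta T_j$. Since $\Pi$ is decreasing, the Mecke formula shows that $\cI$ has a density which is decreasing in each coordinate.

Adding a constant to the field shows that $W(x)\,dx$ is homogeneous of degree $p+kg=\theta+k$. It is non-zero because $h<1/k$. It also gives finite mass to $\{\min_jx_j\le1\}$. Indeed, after integrating out $\mathbf c$ and applying Girsanov's theorem at the $k$ separated points, this mass is bounded by negative moments of the quantum lengths of arcs of fixed size and of a stable variable. All such moments are finite.

The set $\{2y\le\min_jx_j<4y\}$ therefore contributes at most $Cy^\theta\cI([y,2y]^k)$ to $Z(\xi)$. For a small $\eps>0$, the set $[\eps y,y]^k$ contributes at least $C^{-1}y^\theta\cI([y,2y]^k)$. Summing over dyadic $y$ completes the proof.
\end{proof}

\section{The persistence exponent as a Perron eigenvalue}\label{sec:perron}
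Define
\[
\theta_*=\sup\{\theta\ge0:\E M_\one^\theta<\infty\}.
\]
In this section we show that $\theta_*$ is the critical value in Proposition~\ref{prop:kpz}. We then identify it through a linear operator.

\subsection{Comparison of exponents}
Fix $y\ge0$, and restart each subordinator at the passage time used in computing $\Psi_w(y)$. Overshoots are non-negative, so
\begin{equation}\label{eq:restart}
\Psi_w(x)\le\Psi_w(y)+\Psi'_0(x-y)\qquad\text{for }x\ge y,
\end{equation}
where $\Psi'$ is a copy of $\Psi$ independent of $\Psi_w|_{[0,y]}$.

\begin{lemma}\label{lem:apriori}
We have $0<\theta_*\le\beta$.
\end{lemma}
\begin{proof}
With probability at least $cy^{-\beta}$ we have $\psi_1(1)>y$ and $\psi_j(y)>y$ for all $j\ge2$. Then $M_\one>y$, which gives the upper bound.

Let $X=\Psi_\one(1)$. By \eqref{eq:psi} below, $X$ has a finite positive moment and $\P[X\le1]>0$. So $\E[X^\eps;X>1]<1$ for small $\eps>0$. If $X\le1$ then $M_\one\le1$. Otherwise \eqref{eq:restart} gives $M_\one\le X(1+M')$, where $M'$ is an independent copy of $M_\one$. Iterating this bound gives $\E M_\one^\eps<\infty$.
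\end{proof}

Let $o$ be uniform on $[1,2]^k$. Start from the stock $-o$, and let $-O$ be the stock at the first deadlock.

\begin{proposition}\label{prop:compare}
The first deadlock exists almost surely. Both $\E|O|^\theta$ and $\sum_{y\in2^\Z}y^\theta\cI([y,2y]^k)$ are finite for $0<\theta<\theta_*$ and infinite for $\theta>\theta_*$.
\end{proposition}
\begin{proof}
We will insert large jumps in the following way. For large $y$, let $\zeta_j$ be the time of the first jump of $(S_j,T_j)$ of size at least $y^{1-\eps}$. Outside an event whose probability decays faster than any power of $y$, all coordinates are at most $y$ before these times. The jumps at the $\zeta_j$ are independent of the paths before. For any open box $B\subset(0,\infty)^2$, they all lie in $yB$ with probability at least $cy^{-k\eps}$.

\smallskip\noindent\emph{Divergence.}
Start from $-o$, or from $\mu$ restricted to $[\frac12,1]\times[-1,0]^{k-1}$. With positive probability, each subordinator stays below $\frac14$ until it makes a jump in $[0,1]\times[5,6]$. The stock is then in $[1,8]^k$, and no deadlock has occurred. In the case of $\mu$, the orbit of $0$ has also passed these jumps. So we may start from an absolutely continuous law on $[1,8]^k$.

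For such a stock, with probability at least $\P[M_\one>y]$ up to a negligible error, there is no deadlock before $\zeta$. If the jumps at $\zeta$ lie in $y([9,10]\times[2,3])$, then $\zeta$ is the first deadlock and $|O|\ge y$. If they lie in $y([2,3]\times[13,14])$, then $\zeta$ is a reachable cut with stock in $[8y,16y]^k$. Since $\eps$ is arbitrary, both quantities are infinite for $\theta>\theta_*$.

\smallskip\noindent\emph{Convergence of the series.}
Consider a reachable cut with stock in $[y,2y]^k$. With conditional probability at least $c$, each subordinator then increases by at most $y/4$ before making a jump in $y([9,10]\times[0,1])$. These jumps form a deadlock, and no later cut is reachable. Hence $\cI([y,2y]^k)$ is at most a constant times the measure of the event that such a cut exists. On this event $M_w\ge\Delta T_k\ge y$. So $\cI([y,2y]^k)\le C\,\P[M_\one\ge y]$, which suffices.

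\smallskip\noindent\emph{Moments of $O$.}
Write $\Psi=\Psi_{-o}$, and let $X\in[1,\infty]$ be its first positive fixed point. Fix $\theta<\theta_*$. An increasing function cannot pass from above the diagonal to below it without a fixed point. So on $(0,X)$ the graph of $\Psi$ lies first below the diagonal and then above it.

Let $E_y$ be the event that $\Psi(x)<x$ on $(0,y]$. Define $\widetilde\psi_j$ like $\psi_j$, with $S_j$ and $T_j$ exchanged. Then $\psi_j(x)\le x'$ implies $x\le\widetilde\psi_j(x')$. So on $E_y$ we have
\[
x<\widetilde\psi_1\big(3+\widetilde\psi_2(\cdots\widetilde\psi_k(3+x))\big)\qquad\text{for }0\le x\le y-3 .
\]
By the symmetry of $\Phi$, it follows that $\P[E_y]\le\P[3M_\one\ge y-3]\le Cy^{-\theta}$.

Suppose that $E_y$ holds and that $\Psi(x)>x$ on $[2y,Y]$. By \eqref{eq:restart}, $\Psi_0'(x)>x$ on $[y,Y-y]$. This has conditional probability at most $\P[yM_\one\ge Y-2y]\le C(y/Y)^\theta$. Summing over dyadic $y$ gives
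\[
\P[X>Y]\le CY^{-\theta}\log Y .
\]

Finally, if $|O|>y$ then there is no deadlock before $\zeta$. If there is none and the jumps at $\zeta$ lie in $y[2,3]^2$, then $X>y$. So $\P[|O|>y]\le Cy^{k\eps}\P[X>y]$ up to a negligible error. This completes the proof.
\end{proof}

\subsection{The intensity of deadlocks}
Define
\[
\omega(x)=\frac{1-x^g}{1-x},\qquad
\rho(x)=\frac{|\sin2\pi g|}{\pi}\,\frac{x^{2g-1}}{\omega(x)\,(1-2x^g\cos2\pi g+x^{2g})}.
\]
For $a,b\in(0,\infty)^k$, define
\[
m(da)=\prod_{j=1}^k\rho\Big(\frac{a_{j+1}}{a_j}\Big)\frac{da_j}{a_j},\qquad
\Omega(b,a)=\prod_{j=1}^k\omega\Big(\frac{b_j}{a_j}\Big)\omega\Big(\frac{b_j}{a_{j+1}}\Big)\in(0,1).
\]
Let $v(a)=\sum_j\log^+(a_{j+1}/a_j)$, which is at least $\log(\max a/\min a)$. Since $\rho(x)\le C\min(x^{2g-1},x^{-g})$, we have
\begin{equation}\label{eq:mbound}
m(da)\le Ce^{-(3g-1)v(a)}\prod_j\frac{da_j}{a_j}.
\end{equation}
In polar coordinates, $m=\frac{dr}r\otimes\overline m$ for a finite measure $\overline m$ on the simplex $\{|a|=1\}$.

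\begin{lemma}\label{lem:green}
Let $o,b\in(0,\infty)^k$. Starting from the stock $-o$, we have
\[
\E\sum_{l\text{ deadlock}}e^{b\cdot w(l)}=\int e^{-a\cdot o}\,\Omega(b,a)\,m(da).
\]
\end{lemma}
\begin{proof}
Consider one subordinator, and let $\mathfrak o(x)$ be the overshoot of $S$ over the level $x$. For scalars $a,b,s>0$, the compensation formula gives
\[
\int_0^\infty e^{-ax}\,\E\big[e^{-b\,\mathfrak o(x)-s\psi(x)}\big]\,dx=\frac{1-\Phi(b,s)/\Phi(a,s)}{a-b}.
\]
The right side is bounded and analytic in $s\in\mathbb C\setminus(-\infty,0]$, and it vanishes at infinity. So it is the Cauchy integral of its jump across the cut. By \eqref{eq:Phi},
\[
\Phi(a,a'e^{i\pi})=a^{g-1}\omega(a'/a)\,(a^g-e^{2\pi ig}a'^g).
\]
Computing the jump and inverting the Laplace transform in $s$, we get
\begin{equation}\label{eq:intertwine}
\int_0^\infty e^{-ax}\,\frac{\E[e^{-b\,\mathfrak o(x)};\psi(x)\in dy]}{dy}\,dx
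=\int_0^\infty\frac{\rho(a'/a)}a\,\omega\Big(\frac ba\Big)\omega\Big(\frac b{a'}\Big)e^{-a'y}\,da' .
\end{equation}
For $b=0$, scaling and a Mellin transform give
\begin{equation}\label{eq:psi}
\P[\psi(x)\in dy]=\rho(x/y)\,\frac{dy}y .
\end{equation}

Let $K_j(x,y)$ be the density on the left of \eqref{eq:intertwine}, with $b=b_j$ and with the level $x-o_j$ in place of $x$. Set $K_j(x,y)=0$ for $x\le o_j$. Let
\[
\widetilde K_j(a,a')=e^{-ao_j}a^{-1}\rho(a'/a)\,\omega(b_j/a)\,\omega(b_j/a').
\]
Let $K$ and $\widetilde K$ be the compositions of these kernels over $j=1,\dots,k$. Define
\[
A(r)=\int K(x,rx)\,dx,\qquad\widetilde A(r)=\int\widetilde K(ra,a)\,da .
\]
By independence and Fubini's theorem, the two sides of the lemma are $A(1)$ and $\widetilde A(1)$.

By \eqref{eq:intertwine} we have $\int e^{-ax}K(x,y)\,dx=\int\widetilde K(a,a')e^{-a'y}\,da'$. Integrate this against $a^{s-1}y^{s-1}\,da\,dy$ with $\operatorname{Re}s=1$. The integral converges absolutely, because $\int e^{-ao_1}\omega(b_1/a)\frac{da}a<\infty$. We find that $A$ and $\widetilde A$ have the same Mellin transform. Hence they agree almost everywhere.

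It remains to check that both are continuous. For $\widetilde A$ this follows from dominated convergence. For $A$ we use \eqref{eq:psi} and the bound $\E e^{-b\,\mathfrak o(x)}\le Cx^{\beta-1}$. They show that the composition of the first $k-1$ kernels at $(x,x')$ is at most $Cx^{\beta-1}/x'$. This bound times $K_k(x',x)$ is integrable over $x>o_1/2$. Since dilations act continuously on $L^1$, the function $A$ is continuous at $1$.
\end{proof}

\subsection{The eigenvalue equation}
Let $B_\theta$ be the space of continuous functions on $[0,\infty)^k\setminus\{0\}$ that are homogeneous of degree $\theta$. We identify it with the space of continuous functions on the simplex. For $0<\operatorname{Re}\theta<g$, define
\[
\cD_\theta f(b)=\int\big(1-\Omega(b,a)\big)f(a)\,m(da),\qquad f\in B_\theta .
\]
By \eqref{eq:mbound} and the bound $1-\omega(x)\le Cx^g$, this is an analytic family of compact operators. For real $\theta$ it is strongly positive. By the Krein--Rutman theorem, its spectral radius $\Lambda(\theta)$ is a simple eigenvalue. It has a positive eigenfunction $\varphi_\theta$, which we normalize by $\varphi_\theta(\one)=1$. Both depend analytically on $\theta$, and $\log\Lambda$ is convex by H\"older's inequality.

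\begin{proposition}\label{prop:root}
We have $\Lambda>1$ on $(0,\theta_*)$ and $\Lambda(\theta_*)=1$.
\end{proposition}
\begin{proof}
Decompose the sum in Lemma~\ref{lem:green} at the first deadlock. This gives
\[
\E e^{-b\cdot O}=\int\big(\E e^{-a\cdot o}-\E e^{-a\cdot O}\big)\,\Omega(b,a)\,m(da).
\]
The difference of expectations is $m$-integrable, so we may let $b\to0$. Subtract the identity from this limit, replace $b$ by $rb$, and integrate against $r^{-\theta-1}dr$. With $\chi_\theta(b)=\E(b\cdot O)^\theta$ and $\chi^0_\theta(b)=\E(b\cdot o)^\theta$, we obtain
\begin{equation}\label{eq:renewal}
(\cD_\theta-1)\chi_\theta=\cD_\theta\chi^0_\theta\qquad\text{for }0<\operatorname{Re}\theta<\theta_* .
\end{equation}
Let $\nu_\theta$ be the positive left eigenmeasure of $\cD_\theta$. Then $(\Lambda-1)\nu_\theta(\chi_\theta)=\Lambda\,\nu_\theta(\chi^0_\theta)>0$, which proves the first claim.

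Suppose that $\Lambda(\theta_*)>1$. Then $\nu_\theta(\chi_\theta)$ stays bounded as $\theta\uparrow\theta_*$, and hence so does $\chi_\theta(\one)=\E|O|^\theta$. By the Riemann--Lebesgue lemma, $\|\cD_\theta\|\to0$ as $\operatorname{Im}\theta\to\infty$. So the analytic Fredholm theorem applies to \eqref{eq:renewal}, and $\E|O|^\theta$ extends meromorphically to $0<\operatorname{Re}\theta<g$. This strip contains $\theta_*$ by Lemma~\ref{lem:apriori}. The extension has no pole at $\theta_*$, so it is analytic there. This contradicts Landau's theorem, because $\theta_*$ is the abscissa of convergence by Proposition~\ref{prop:compare}.
\end{proof}

\section{The quantum Wronskian and the integral equation}\label{sec:wronskian}
In this section we compute $\Lambda(\theta)$ for $0<\theta\le\theta_*$. We use the double sine function $\sS$ and the weights $V_\alpha(y)=\sS(\alpha+iy)\sS(\alpha-iy)$. Their properties are recalled in Appendix~\ref{app}.

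\subsection{Commuting operators}
Set
\[
\omega_u(e^{2\pi y/g})=e^{-2\pi(\delta+u)y/g}V_{g-u}(y),\qquad
\Omega_u(b,a)=\prod_j\omega_u\Big(\frac{b_j}{a_j}\Big)\omega_{-u}\Big(\frac{b_j}{a_{j+1}}\Big).
\]
By \eqref{eq:elementary}, $\omega_0=\omega$. In the coordinates $b_j=e^{2\pi x_j/g}$ and $a_j=e^{2\pi y_j/g}$, we have
\begin{equation}\label{eq:FV}
\begin{aligned}
\Omega_u(b,a)&=\prod_j(a_j/b_j)^{2\delta}\,V_{g-u}(x_j-y_j)\,V_{g+u}(x_j-y_{j+1}),\\
m(da)&=\prod_j\frac{2|\sin2\pi g|}g\,V_{2\delta}(y_j-y_{j+1})\,dy_j .
\end{aligned}
\end{equation}
These are Faddeev--Volkov weights on a ring of triangles. The factors $(a_j/b_j)^{2\delta}$ cancel at the intermediate point when two kernels are composed.

For $f\in B_\theta$, define
\begin{equation}\label{eq:Qop}
\bQ_\theta(u)f(b)=\int\big(\Omega_u(b,a)-1_{|a|>1}\big)f(a)\,m(da)-\frac{\overline m(f)}\theta .
\end{equation}
By \eqref{eq:asym}, $\omega_u(r)=1+O(r^g)$ as $r\to0$, and $\omega_u(r)\sim r^{-2(\delta+u)}$ as $r\to\infty$. Hence
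\[
|\Omega_u(b,a)|\le C\exp\big(2(|\operatorname{Re}u|-\delta)_+\,v(a)\big).
\]
Moreover, for $|b|=1$ we have $|\Omega_u(b,a)|\le Ce^{Cv(a)}|a|^{4\delta}$. Together with \eqref{eq:mbound}, these bounds show the following. For fixed $u$ with $|\operatorname{Re}u|<g$, there is $\eps>0$ such that $\bQ_\theta(u)$ is bounded and analytic in $(\theta,u)$ when
\begin{equation}\label{eq:domain}
\theta\ne0,\qquad-\eps<\operatorname{Re}\theta<\min(g,\,2g-2|\operatorname{Re}u|).
\end{equation}

For $\operatorname{Re}\theta<0$, the kernel of $\bQ_\theta(u)$ with respect to $m$ is $\Omega_u$. For $\operatorname{Re}\theta>0$ it is $\Omega_u-1$, so that $\bQ_\theta(0)=-\cD_\theta$. By analytic continuation in $\theta$, each identity between compositions of the kernels $\Omega_u$ gives the same identity for the operators with $\theta>0$.

\begin{lemma}\label{lem:commute}
The operators $\bQ_\theta(u)$ commute with each other.
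\end{lemma}
\begin{proof}
By analyticity we may take $-\delta<u<u'<\delta$. Compose $\Omega_u$ with $\Omega_{u'}$, and call the three sets of coordinates $x$, $y$ and $x'$. Use \eqref{eq:star} to replace each triangle $(x_j,y_j,y_{j+1})$ by a star with center $s_j$ and indices $g-\delta$, $\delta-u$, $\delta+u$. The constant produced by each triangle depends on $u$ only through $[\sS(2\delta+2u)\sS(2\delta-2u)]^{-1}$.

Each $y_j$ is now joined to $s_{j-1},x'_j,s_j,x'_{j+1}$, with indices
\[
\delta+u,\qquad g-u',\qquad\delta-u,\qquad g+u' .
\]
Applying \eqref{eq:starstar} exchanges $u$ and $u'$ in these indices, and its prefactor changes $u$ to $u'$ in the constant. The remaining factors are
\[
\frac{V_{\eta+u-u'}(s_{j-1}-x'_j)}{V_{\eta+u-u'}(s_j-x'_{j+1})},
\]
and their product over $j$ is one.
\end{proof}

\subsection{A trace identity}
Let $\sigma,\alpha,\alpha'>0$ have sum $\eta$. For $x\in\R$, define the kernel
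\[
P_x(y',y)=\frac{V_\sigma(y'-y)\,V_\alpha(y)\,V_{\alpha'}(y-x)}{V_{\alpha+\sigma}(y')\,V_{\alpha'+\sigma}(y'-x)} .
\]
By \eqref{eq:star}, its integral over $y$ does not depend on $y'$. It equals
\[
N(x)=\sqrt g\,\sS(2\sigma)\sS(2\alpha)\sS(2\alpha')\,V_{\eta-\sigma}(x).
\]
Let $\widetilde P_x$ be given by the same formula as $P_x$, with $\alpha$ and $\alpha'$ both increased by $g/2$. We write $\operatorname{tr}$ for the integral of a kernel over the diagonal.

\begin{lemma}\label{lem:trace}
For all $x_1,\dots,x_k\in\R$,
\[
\operatorname{tr}(P_{x_1}\cdots P_{x_k})-\operatorname{tr}(\widetilde P_{x_1}\cdots\widetilde P_{x_k})=\prod_{j=1}^kN(x_j).
\]
\end{lemma}
\begin{proof}
In both traces the integrand is $O(e^{-4\pi\sigma\sum_j|y_j|/g})$. So both sides are analytic in the parameters, and we may assume that $\sigma>g/2$. By \eqref{eq:asym},
\[
|P_x(y',y)|\le Ce^{-4\pi\sigma|y|/g},\qquad
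|\widetilde P_x(y',y)|\le Ce^{-2\pi|y'|}e^{-2\pi(2\sigma-g)|y|/g}.
\]
These bounds hold for $|\operatorname{Im}y'|\le g/2$, and the second also allows $|\operatorname{Im}y|\le g/2$. The kernels are analytic in these strips.

Let $\nabla f(y)=f(y+ig/2)-f(y-ig/2)$. We claim that
\begin{equation}\label{eq:darboux}
\nabla_{y'}P_x+\nabla_y\widetilde P_x=0 .
\end{equation}
Set $A=\pi\alpha$, $B=\pi\alpha'$ and $(X,Y,Y')=i\pi(x,y,y')$. By \eqref{eq:shift}, the left side of \eqref{eq:darboux} is a common factor times the part of
\[
\cos(A+B+Y'-Y)\cos(B-Y')\cos(A-Y'+X)+\cos(A+B-Y'+Y)\sin(A-Y)\sin(B-Y+X)
\]
that is odd in $(X,Y,Y')$. Four times this expression equals
\[
\cos(3Y'-Y-X)-\cos(3Y-Y'-X)+2\cos2A\cos(Y'-Y+X)+2\cos2B\cos(Y'-Y-X),
\]
which is even. This proves \eqref{eq:darboux}.

By shifting contours, \eqref{eq:darboux} gives $\nabla P_xf=\widetilde P_x\nabla f$ for bounded analytic $f$. So \eqref{eq:darboux} also holds for the two products in the statement, which we call $P$ and $\widetilde P$. Let
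\[
E(r)=\int\big(P(y+r,y)-\widetilde P(y+r,y)\big)\,dy .
\]
Another shift of contour gives $\nabla E=0$. Thus $E$ extends to a bounded periodic entire function, and it is constant. As $r\to+\infty$, the second term in $E(r)$ tends to $0$. The first tends to $\int P(+\infty,y)\,dy=\prod_jN(x_j)$ by dominated convergence. Hence $E(0)=\prod_jN(x_j)$.
\end{proof}

\subsection{The Wronskian identity}
For $0<\theta\le\beta$ and $|\operatorname{Im}\lambda|<2g$, define
\begin{equation}\label{eq:F}
F(\lambda)=F_\theta(\lambda)=\int\Big[1-\prod_j\omega\Big(\frac{e^{\pi\lambda/g}}{a_j}\Big)\omega\Big(\frac{e^{-\pi\lambda/g}}{a_j}\Big)\Big]\varphi_\theta(a)\,m(da).
\end{equation}
Here $\omega(e^s)$ is regarded as an analytic function of $s$, which is bounded on closed substrips of $\{|\operatorname{Im}s|<2\pi\}$. The function $F$ is analytic and even. It is positive on $\R$, and $F(0)=\Lambda(\theta)$.

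\begin{proposition}\label{prop:wronskian}
For $\lambda\in\R$,
\begin{equation}\label{eq:wronskian}
F(\lambda+i\delta)F(\lambda-i\delta)-F(\lambda+i\eta)F(\lambda-i\eta)=F(2i\delta)\,t(\lambda)^k .
\end{equation}
Moreover, there is $c_\theta>0$ such that
\begin{equation}\label{eq:growth}
F(\lambda)=c_\theta\,e^{\pi\theta\lambda/g}\big(1+O(e^{-2\pi\theta\operatorname{Re}\lambda/g})\big)\qquad\text{as }\operatorname{Re}\lambda\to+\infty .
\end{equation}
This holds uniformly for $|\operatorname{Im}\lambda|\le1$ and locally uniformly in $\theta$.
\end{proposition}
\begin{proof}
Since $\Lambda(\theta)$ is simple, Lemma~\ref{lem:commute} shows that $\varphi_\theta$ is an eigenfunction of every $\bQ_\theta(u)$. We find the eigenvalue by evaluating at $b=\one$. Since $V_{g-u}(y)V_{g+u}(y)=V_g(y+iu)V_g(y-iu)$, it equals $-F(2iu)$.

Let $u$ be real and small. Compose $\Omega_{u+\eta/2}$ with $\Omega_{u-\eta/2}$, and set $b=\one$. Use \eqref{eq:FV} and $V_\alpha V_{2\eta-\alpha}=1$. Apart from the common powers and the constants in $m$, the resulting kernel is the first trace in Lemma~\ref{lem:trace}, with
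\[
\sigma=2\delta,\qquad\alpha=g-\frac\eta2-u,\qquad\alpha'=g-\frac\eta2+u .
\]
Since $\eta-g=\delta$, the composition of $\Omega_{u+\delta/2}$ with $\Omega_{u-\delta/2}$ gives the second trace in the same way. The kernel $\Omega_\delta(\one,\cdot)$ corresponds to $\prod_jV_{\eta-2\delta}(x_j)$. By \eqref{eq:tV}, the constants multiply to $t(2iu)^k$. Therefore
\[
\big[\bQ_\theta(u+\tfrac\eta2)\bQ_\theta(u-\tfrac\eta2)-\bQ_\theta(u+\tfrac\delta2)\bQ_\theta(u-\tfrac\delta2)\big]f(\one)=t(2iu)^k\,\bQ_\theta(\delta)f(\one).
\]
Condition \eqref{eq:domain} holds because $\beta<2g-\eta$. Taking $f=\varphi_\theta$ gives \eqref{eq:wronskian} for small imaginary $\lambda$. It extends to real $\lambda$ by analytic continuation.

For \eqref{eq:growth}, drop the factors containing $e^{-\pi\lambda/g}$ from \eqref{eq:F}. By homogeneity, what remains equals $c_\theta e^{\pi\theta\lambda/g}$, and the error is $O(e^{-\pi\theta\operatorname{Re}\lambda/g})$.
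\end{proof}

\begin{remark}\label{rmk:check}
We compare \eqref{eq:wronskian} with the two known cases, which are not covered by our proof. By \eqref{eq:tV}, $t(\lambda)$ is proportional to $V_g(\lambda+i\delta)V_g(\lambda-i\delta)$. For $k=1$ and $k=2$, this suggests the functions
\[
V_g(\lambda)\cosh\frac{\pi p\lambda}g\qquad\text{and}\qquad
V_g(\lambda)^2\Big(\cosh\frac{\pi p\lambda}g+A\coth(\pi\lambda)\sinh\frac{\pi p\lambda}g\Big).
\]
They have the growth \eqref{eq:growth}. Up to normalization, they solve \eqref{eq:wronskian} when they have no pole at $\lambda=ig$. For $k=1$ this condition is $\cos\pi p=0$, which gives the one-arm exponent of \cite{SSW}. For $k=2$, eliminating $A$ gives $g\sin2\pi p=p\sin2\pi g$. This is the backbone equation of \cite{NQSZ}.
\end{remark}

\subsection{Absence of zeros: proof of Theorem~\ref{thm:main}}
\begin{lemma}\label{lem:Kpos}
If $L$ is even and integrable, then $|\cK L(\lambda)|\le C(1+\lambda^2)\|L\|_1$. If moreover $L\ge0$, then $\cK L\ge0$.
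\end{lemma}
\begin{proof}
The bound follows from the definition, since $2\delta<\eta$. For the second claim, consider the functions
\[
\frac{x\cosh\delta x}{\sinh(x/2)},\qquad\frac x{\sinh(gx/2)},\qquad
\frac{\cosh\delta x-1}{x\sinh(gx/2)}=\int_0^\delta\frac{\sinh sx}{\sinh(gx/2)}\,ds .
\]
Since $\delta<1/4<g/2$, all three have positive Fourier transforms. The product of the first two shows that $(\cK L)''\ge0$. The product of the first and third shows that $\cK L(0)\ge0$. As $\cK L$ is even, it is non-negative.
\end{proof}

Let $\Sigma=\{|\operatorname{Im}\lambda|\le\eta\}$.

\begin{lemma}\label{lem:tba}
Suppose that $F_\theta$ has no zero in $\Sigma$. Then
\[
L(\lambda)=2\log\frac{|F_\theta(\lambda+i\delta)|}{|F_\theta(\lambda+i\eta)|}
\]
is a non-negative solution of \eqref{eq:tba} with $z=1/\Lambda(\theta)$, and $\int L=2\pi\theta$.
\end{lemma}
\begin{proof}
The function $F$ is real on the imaginary axis and $F(0)>0$, so $F(2i\delta)>0$. By \eqref{eq:wronskian}, $L>0$ and
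\begin{equation}\label{eq:Y}
1-e^{-L(\lambda)}=z\,t(\lambda)^k\,\frac{F(0)F(2i\delta)}{F(\lambda+i\delta)F(\lambda-i\delta)} .
\end{equation}
Let $f=\log F$. By \eqref{eq:growth}, $f''$ decays exponentially in $\Sigma$. We also have
\[
L(\lambda)=f(\lambda+i\delta)+f(\lambda-i\delta)-f(\lambda+i\eta)-f(\lambda-i\eta).
\]
Taking Fourier transforms gives
\[
\widehat{f''}(x)=\frac{x^2\,\widehat L(x)}{4\sinh(x/2)\sinh(gx/2)} .
\]
At $x=0$ the left side equals $2\pi\theta/g$ by \eqref{eq:growth}. Hence $\int L=2\pi\theta$. Next,
\[
f(\lambda)-f(0)=\frac1{2\pi}\int\frac{1-\cos\lambda x}{x^2}\,\widehat{f''}(x)\,dx .
\]
This shows that the last fraction in \eqref{eq:Y} equals $e^{-\cK L(\lambda)}$.
\end{proof}

\begin{proposition}\label{prop:zeros}
For $0<\theta\le\theta_*$, the function $F_\theta$ has no zero in $\Sigma$.
\end{proposition}
\begin{proof}
Let $\Theta$ be the set of $\theta\in(0,\theta_*]$ for which this holds. It is relatively open by \eqref{eq:growth}.

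We next show that $\Theta$ contains all small $\theta$. By \eqref{eq:Qop}, $\cD_\theta f=\theta^{-1}\overline m(f)+O(\|f\|)$ on the simplex as $\theta\downarrow0$. So $\Lambda(\theta)\to\infty$ and $\varphi_\theta\to1$ uniformly there. For $\operatorname{Re}\lambda\ge0$, rescale $a$ by $e^{\pi\operatorname{Re}\lambda/g}$ in \eqref{eq:F}. This gives
\[
F_\theta(\lambda)=e^{\pi\theta\operatorname{Re}\lambda/g}\big(\theta^{-1}\overline m(\varphi_\theta)+O(1)\big),
\]
uniformly in $\lambda\in\Sigma$. This is non-zero for small $\theta$.

Finally we show that $\Theta$ is relatively closed. For $\theta\in\Theta$ we have $z\le1$ by Proposition~\ref{prop:root}. So Lemmas~\ref{lem:Kpos} and~\ref{lem:tba} give
\[
|F_\theta(\lambda+i\eta)|^2\ge\big(1-t(0)^k\big)\,|F_\theta(\lambda+i\delta)|^2\qquad\text{for }\lambda\in\R .
\]
This inequality persists at a limit point of $\Theta$. At such a point, Hurwitz's theorem excludes zeros in the interior of $\Sigma$. The inequality then excludes them on the boundary.
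\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The function $\log\Lambda$ is convex and tends to $\infty$ at $0$. By Proposition~\ref{prop:root}, its first zero is $\theta_*$. Hence $\theta\mapsto z=1/\Lambda(\theta)$ is a homeomorphism from $(0,\theta_*]$ to $(0,1]$, and its inverse is analytic on $(0,1)$. Lemma~\ref{lem:tba} and Proposition~\ref{prop:zeros} now give a family $(L_z)$ with the required properties. It satisfies $\int L_1=2\pi\theta_*$.

By Lemma~\ref{lem:Kpos}, the right side of \eqref{eq:tba} is a Lipschitz map on the even non-negative functions in $L^1$. Its Lipschitz constant is at most
\[
C\int(1+\lambda^2)\,\frac{z\,t(\lambda)^k}{1-z\,t(\lambda)^k}\,d\lambda .
\]
For small $z$ this is less than one, so the solution is unique. By analytic continuation the whole family is unique, and $\theta_k=\theta_*$.

The statement about $Z(\xi)$ now follows from Propositions~\ref{prop:kpz} and~\ref{prop:compare}, since $Z$ is increasing.
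\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:large}]
By Lemma~\ref{lem:Kpos}, $L_1\le-\log(1-t^k)$. So $\theta_k$ is exponentially small, and $0\le\cK L_1\le C(1+\lambda^2)\theta_k$. Inserting this in \eqref{eq:tba} gives $2\pi\theta_k\sim\int t^k$. It remains to expand \eqref{eq:xi} and to note that $(1-g)^2/(2g)=(1-c)/12$.
\end{proof}

\section{Monochromatic arms in the random-cluster model}\label{sec:fk}
In this section we prove Theorem~\ref{thm:fk}. Besides positive association, we use the following standard consequences of the crossing estimates for $q\in[1,4)$; see \cite{DST,DMT}.
\begin{enumerate}
\item[(a)] Events in separated annuli are independent up to constants. Arms can be separated and extended at constant cost. In particular, $\pi_k$ is quasi-multiplicative.
\item[(b)] The number of loops that cross an annulus of fixed shape has bounded moments of all orders.
\item[(c)] The alternating four-arm exponent is less than $2$. The probability of six arms of cyclic types open, open, dual, open, open, dual from radius $n$ to radius $N$ is $O((n/N)^{2+\eps})$.
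\end{enumerate}

Couple the lattice models so that the loops converge almost surely. Suppose that two arcs of limiting loops touch from the outside. Then, with probability tending to one, the corresponding dual paths are separated nearby by a single open edge. Indeed, otherwise Menger's theorem gives two disjoint open paths between them. This produces the six arms in (c), which a union bound excludes. Conversely, a macroscopic circuit that crosses $j$ open edges converges along a subsequence to a closed curve made of at most $\max(j,1)$ arcs of loops.

\begin{proof}[Proof of Theorem~\ref{thm:fk}]
Let $\mathcal N(r)$ be the number of $k$-connected $h$-separated pockets with conformal radius in $[r,2r]$.

\smallskip\noindent\emph{Lower bound.}
Let $\xi>\xi_k(\kappa)$. By Theorem~\ref{thm:main}, there are arbitrarily small $r$ with $\E\mathcal N(r)\ge r^\xi$. By the Beurling estimate, each side of such a pocket has diameter at least $cr$ and comes within $Cr$ of the origin. By (b), all moments of $\mathcal N(r)$ are bounded. H\"older's inequality then gives $\P[\mathcal N(r)\ge1]\ge r^{\xi+o(1)}$ along these $r$.

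On this event, for a fine mesh, the walls correspond to dual clusters. Together with $k$ open edges they form a circuit, and no circuit outside it crosses fewer than $k$ open edges. By Menger's theorem, $k$ edge-disjoint open paths join $\partial\D$ to these edges. We continue each path along one side of the pocket until it comes within $Cr$ of the origin. Hence
\[
\liminf_{N\to\infty}\pi_k(CrN,N)\ge r^{\xi+o(1)}
\]
along the same values of $r$. By quasi-multiplicativity, $\pi_k(k,N)\ge N^{-\xi-o(1)}$.

\smallskip\noindent\emph{Upper bound.}
Let $n=rN$. Place $k$ small boxes at equal distances on the circle of radius $n/2$. Consider the event that all of the following hold.
\begin{itemize}
\item Each box contains an open edge, and consecutive ones are joined by dual paths close to the circle.
\item From each of these edges, an open path runs inwards close to its ray and reaches a common open circuit around $0$.
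\item From each of these edges, an open path runs outwards close to its ray and reaches radius $2n$.
\end{itemize}
By (a), (c) and the second moment method, this event has probability at least $c$.

Now require in addition $k$ disjoint open circuits between radii $3n/2$ and $2n$, and $k$ edge-disjoint open paths from radius $n$ to the wired boundary at radius $N$. All requirements beyond radius $n$ are increasing. So by (a) and positive association, the whole event has probability at least $c\,\pi_k(n,N)$.

Removing $k-1$ edges leaves one short path, one circuit and one long path intact. So no circuit outside the dual paths crosses fewer than $k$ open edges. In the limit we obtain a $k$-connected pocket with conformal radius at most $r$. It is $h$-separated for some fixed $h>0$. For $0<\xi<\xi_k(\kappa)$, Theorem~\ref{thm:main} gives
\[
\limsup_{N\to\infty}\pi_k(rN,N)\le C\,Z(\xi)\,r^\xi .
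\]
By quasi-multiplicativity, $\pi_k(k,N)\le N^{-\xi+o(1)}$.
\end{proof}

\appendix
\section{Background on special functions}\label{app}
The double sine function with periods $1$ and $g$ is defined for $0<\operatorname{Re}s<2\eta$ by
\begin{equation}\label{eq:Sdef}
\log\sS(s)=\int_0^\infty\Big(\frac{\sinh((\eta-s)x)}{2\sinh(x/2)\sinh(gx/2)}-\frac{2(\eta-s)}{gx}\Big)\frac{dx}x .
\end{equation}
It extends meromorphically, with poles only on $(-\infty,0]$. It satisfies $\sS(g)=\sqrt g$ and
\[
\sS(s+g)=2\sin(\pi s)\,\sS(s),\qquad\sS(s+1)=2\sin(\pi s/g)\,\sS(s),\qquad\sS(s)\,\sS(2\eta-s)=1 .
\]
Let $V_\alpha(y)=\sS(\alpha+iy)\sS(\alpha-iy)$. As $\operatorname{Re}y\to+\infty$, locally uniformly in $\alpha$ and $\operatorname{Im}y$,
\begin{equation}\label{eq:asym}
V_\alpha(y)=e^{-2\pi(\eta-\alpha)y/g}\big(1+O(e^{-2\pi\operatorname{Re}y})\big).
\end{equation}

The functional equations give
\begin{equation}\label{eq:shift}
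V_\alpha\big(y\pm\tfrac{ig}2\big)=2\sin\pi\big(\alpha-\tfrac g2\mp iy\big)\,V_{\alpha-g/2}(y)
=\frac{V_{\alpha+g/2}(y)}{2\sin\pi(\alpha-\frac g2\pm iy)},
\end{equation}
as well as
\begin{equation}\label{eq:elementary}
V_g(y)=\frac{\sinh\pi y}{\sinh(\pi y/g)},\qquad
V_{2\delta}(y)\,V_g(y)=\frac1{2\cosh2\pi y-2\cos2\pi g}.
\end{equation}
They also show that the function \eqref{eq:t} satisfies
\begin{equation}\label{eq:tV}
t(\lambda)=\frac{2|\sin2\pi g|}{\sqrt g}\,\sS(4\delta)\,V_{\eta-2\delta}(\lambda),\qquad
V_{\eta-2\delta}(\lambda)=V_g(\lambda+i\delta)V_g(\lambda-i\delta),\qquad t(i\delta)=1 .
\end{equation}
The inequalities $t(\lambda)\le t(0)<t(i\delta)$ follow from \eqref{eq:Sdef}.

We use the star-triangle relation of Faddeev and Volkov \cite{FV,BMS}. If $\alpha_1,\alpha_2,\alpha_3>0$ have sum $\eta$, then
\begin{equation}\label{eq:star}
\int_\R\prod_{i=1}^3V_{\alpha_i}(y-x_i)\,dy=\sqrt g\,\prod_{i=1}^3\sS(2\alpha_i)\prod_{i<j}V_{\alpha_i+\alpha_j}(x_i-x_j).
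\end{equation}

Now let $\alpha_1,\dots,\alpha_4\in(0,\eta)$ have sum $2\eta$, and suppose that $\eps=\eta-\alpha_1-\alpha_2$ is positive. Write $J(\alpha_1,\dots,\alpha_4)=\int\prod_iV_{\alpha_i}(y-x_i)\,dy$. Then
\begin{equation}\label{eq:starstar}
J(\alpha_1,\alpha_2,\alpha_3,\alpha_4)=\frac{V_{\eta-\eps}(x_1-x_2)}{V_{\eta-\eps}(x_3-x_4)}\,\prod_{i=1}^4\sS(2\alpha_i)\cdot J(\eta-\alpha_2,\eta-\alpha_1,\eta-\alpha_4,\eta-\alpha_3).
\end{equation}
To see this, integrate
\[
V_{\alpha_1}(y-x_1)\,V_{\alpha_2}(y-x_2)\,V_\eps(y-y')\,V_{\eta-\alpha_4}(y'-x_3)\,V_{\eta-\alpha_3}(y'-x_4)
\]
over $(y,y')\in\R^2$ in the two possible orders, applying \eqref{eq:star} to the inner integral.

\end{document}
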